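\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\ee}{\mathbf e}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Coulombic wave functions at all coalescence points]{Analytic structure of Coulombic wave functions at all coalescence points}
\author{Claude}
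\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the analytic structure of solutions of Coulombic many-particle Schr\"odinger equations near an arbitrary point of configuration space. About every point the solution is the sum of a Fock series in $r$ and $r^2\log r$, which converges up to the nearest collision plane not passing through that point. In particular, every eigenfunction of an $N$-electron atom is represented by its Fock series on all of $\R^{3N}$. We also resolve all the singularities in the angular variables: in iterated polar coordinates the solution is a real analytic function of the coordinates and of the quantities $r_j^2\log r_j$, where the $r_j$ are the radii of the nested clusters. The proofs use the Mellin transform, a weighted bound for spherical harmonics, and an induction over clusters.
\end{abstract}

\maketitle

\section{Introduction and results}

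\subsection{Introduction}
The behaviour of a Coulombic wave function $\psi$ where particles meet limits the accuracy with which $\psi$ can be approximated by smooth functions. Kato \cite{Kato} showed that $\psi$ is locally Lipschitz. Fournais, M.~and T.~Hoffmann-Ostenhof and S{\o}rensen \cite{FHHS05} found an explicit factor whose removal leaves a $C^{1,1}$ function. Extending a one-particle result of Hill \cite{Hill}, they then proved \cite[Theorem 1.4]{FHHS09} that
\begin{equation}\label{eq:old}
 \psi=\psi^{(1)}+|x_1|\,\psi^{(2)},\qquad \psi^{(1)},\psi^{(2)}\text{ real analytic},
\end{equation}
near a point where the first electron is at a nucleus and no other collision occurs. They proved the analogous formula for an isolated collision of two electrons.

Much less is known at the other coalescence points. For the triple collision in helium, Fock \cite{Fock} proposed an expansion in powers of the hyperradius and of its logarithm. Demkov and Ermolaev \cite{DE} extended it formally to more particles. Convergence for two electrons was studied by Macek \cite{Macek}, Leray \cite{Leray} and Morgan \cite{Morgan}. Morgan constructed $S$-state solutions given by everywhere convergent Fock series, and left open whether the physical eigenfunctions are among them. The later results known to us which cover all coalescence points are estimates rather than representations. They include weighted bounds on derivatives of all orders \cite{ACN,AMN,FS} and the sharp Barron regularity of $\psi$ divided by a Jastrow factor \cite{Ehrlacher,MY}. Asymptotics along the two-particle edges of helium are studied in \cite{FFS}.

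Here we obtain convergent representations at every point, for any number of particles.

Let $d\ge3$ and let $\cA$ be a finite set of affine subspaces of $\R^d$ of codimension three, the \emph{collision planes}. Put $\delta_a(x)=\dist(x,a)$ and $\Sigma=\bigcup_{a\in\cA}a$. We consider distributional solutions $\psi\in W^{1,2}_{\rm loc}(\Omega)$, with $\Omega\subset\R^d$ open, of
\begin{equation}\label{eq:main}
 \Delta\psi=V\psi,\qquad V=W_0+\sum_{a\in\cA}\frac{W_a}{\delta_a},
\end{equation}
where $W_0,W_a:\Omega\to\C$ are real analytic. We call \eqref{eq:main} \emph{purely Coulombic} if these functions are constant. This is the case for the equation $H\psi=E\psi$ of an atom,
\begin{equation}\label{eq:atom}
 H=\sum_{j=1}^N\Big(-\Delta_j-\frac Z{|x_j|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|},\qquad Z>0 .
\end{equation}
It is also the case for molecules with fixed nuclei and, after a linear change of variables, for particles with arbitrary masses and charges. We write $\Sp$ for the unit sphere of $\R^d$.

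We begin with the expansion about a point.

\begin{thm}\label{thm:fock}
Let $\psi$ solve \eqref{eq:main} and let $P\in\Omega$. There are $R>0$ and Lipschitz functions $\psi_{k,p}$ on $\Sp$ such that
\begin{equation}\label{eq:fock}
 \psi(P+r\omega)=\sum_{k=0}^\infty\sum_{p=0}^{[k/2]}r^k(\log r)^p\,\psi_{k,p}(\omega),\qquad 0<r<R,\ \omega\in\Sp,
\end{equation}
and $\sum_{k,p}r^kT^p\|\psi_{k,p}\|_{C^{0,1}(\Sp)}<\infty$ for all $0<r<R$ and $T>0$. In the purely Coulombic case one can take
\begin{equation}\label{eq:radius}
 R=\min\Big\{\dist(P,\partial\Omega),\ \min_{a\not\ni P}\delta_a(P)\Big\}.
\end{equation}
In particular, every eigenfunction of \eqref{eq:atom} has the form
\[
 \psi(r\omega)=F(r,r^2\log r,\omega)\qquad\text{for all }r>0,
\]
where $F:\C^2\to C^{0,1}(\Sp)$ is entire.
\end{thm}

\begin{remark}
The last statement answers Morgan's question affirmatively, for all $N$ and without symmetry assumptions. The radius \eqref{eq:radius} cannot be enlarged in general. Indeed, \eqref{eq:fock} is analytic in $r\in(0,R)$, while $e^{-Z|P+r\omega|/2}$ is not analytic at $r=|P|$ if $\omega=-P/|P|$.
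\end{remark}

The coefficients $\psi_{k,p}$ are themselves singular in the directions along which some of the particles stay together. To describe these singularities we introduce polar coordinates repeatedly.

Place the origin at $P$ and let $\cA_0=\{a\in\cA\mid 0\in a\}$. Given $\cA_j$, let $Y_j=\bigcap_{a\in\cA_j}a$, with $Y_j=\R^d$ if $\cA_j=\emptyset$. If $\cA_j\ne\emptyset$, choose a unit vector $e_{j+1}\perp Y_j$ and put
\[
 \cA_{j+1}=\{a\in\cA_j\mid e_{j+1}\in a\}\subsetneq\cA_j .
\]
The process stops with $\cA_m=\emptyset$, and we call $\ee=(e_1,\dots,e_m)$ a \emph{chain} at $P$. The space $X_j=Y_j\cap Y_{j-1}^\perp$ contains $e_j$, and $\R^d=Y_0\oplus X_1\oplus\dots\oplus X_m$. Accordingly we write
\[
 x=z_0+r_1\omega_1+\dots+r_m\omega_m,\qquad z_0\in Y_0,\quad \omega_j\in X_j\cap\Sp,
\]
and set $\lambda_j=r_j/r_{j-1}$, with $r_0=1$. The \emph{sector} $S_\ee(\varepsilon)$ is the set where
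\[
 |z_0|<\varepsilon,\qquad 0<\lambda_j<\varepsilon,\qquad|\omega_j-e_j|<\varepsilon\qquad(1\le j\le m).
\]
In a sector the colliding particles break up into subclusters on the successive scales $r_1\gg\dots\gg r_m$.

Our main result is the following.

\begin{thm}\label{thm:main}
Let $\psi$ solve \eqref{eq:main} and let $P\in\Omega$.

\noindent{\rm(a)} For every chain $\ee$ at $P$ there is $\varepsilon>0$ such that, on $S_\ee(\varepsilon)$,
\begin{equation}\label{eq:structure}
 \psi=F\big(z_0,\ \omega_1,\dots,\omega_m,\ \lambda_1,\dots,\lambda_m,\ r_1^2\log r_1,\dots,r_m^2\log r_m\big),
\end{equation}
where $F$ is real analytic in a full neighbourhood of $(0,\ee,0,0)$.

\noindent{\rm(b)} However small the numbers $\varepsilon=\varepsilon(\ee)>0$ are chosen, finitely many of these sectors cover $\mathcal N\setminus\Sigma$ for some neighbourhood $\mathcal N$ of $P$.

\noindent{\rm(c)} If $\cA_{m-1}$ consists of one plane, the last logarithm is absent. More precisely, for all directions $\omega_m$,
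\[
 \psi=F^{(1)}+\lambda_mF^{(2)},
\]
where $F^{(1)},F^{(2)}$ are real analytic functions of $z_0$, of $\omega_j,\lambda_j,r_j^2\log r_j$ for $j<m$, and of the vector $\lambda_m\omega_m$.
\end{thm}

\begin{remark}
For $m=1$, part (c) is \eqref{eq:old}. For helium and $|x_1|\ll|x_2|\ll1$, it says that $\psi=F^{(1)}+(|x_1|/|x_2|)F^{(2)}$, with $F^{(i)}$ analytic in
\[
 x_1/|x_2|,\qquad x_2/|x_2|,\qquad |x_2|,\qquad |x_2|^2\log|x_2| .
\]
The variables $z_0,\omega_j,\lambda_j$ are coordinates on the iterated blow-up of configuration space used in \cite{ACN,AMN}. Theorem~\ref{thm:main} thus gives a convergent expansion at every point of every face and corner lying over $\Omega$.
\end{remark}

\begin{cor}\label{cor:nodal}
If $\psi$ is real and $\overline\B\subset\Omega$ is a closed ball, then $\psi|_{\overline\B}$ is definable in the o-minimal structure $\R_{\rm an,exp}$. Consequently $\{\psi=0\}\cap\overline\B$ is a finite union of connected analytic manifolds, and its complement in $\overline\B$ has finitely many components.
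\end{cor}

Two natural simplifications of these results are false. The first is to multiply the formulas \eqref{eq:old} when disjoint pairs collide simultaneously. The second is to lower the degree $[k/2]$ in \eqref{eq:fock}.

\begin{prop}\label{prop:sharp}
{\rm(a)} Let $H$ be as in \eqref{eq:atom} with $N\ge3$. Let $P$ be a point where $x_1=0$ and $x_2=x_3$, with no other collision. If $H\psi=E\psi$ near $P$ and $\psi(P)\ne0$, then $\psi$ is not of the form
\[
 \psi_{00}+|x_1|\psi_{10}+|x_2-x_3|\psi_{01}+|x_1||x_2-x_3|\psi_{11}
\]
with $\psi_{ij}$ real analytic near $P$.

\noindent{\rm(b)} Consider a two-electron atom with a nucleus of finite mass,
\[
 H=-\Delta_\xi-\Delta_\eta-2c\,\nabla_\xi\cdot\nabla_\eta-\frac Z{|\xi|}-\frac Z{|\eta|}+\frac1{|\xi-\eta|},\qquad 0<c<1 .
\]
For all but countably many $c$, and then for all but countably many $Z$, every solution of $H\psi=E\psi$ near $P=0$ with $\psi(0)\neq0$ has $\psi_{k,[k/2]}\not\equiv0$ for all $k$.
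\end{prop}

\begin{remark}
The non-vanishing assumptions hold for positive ground states. For a fixed nucleus ($c=0$) it is known that $\psi_{2,1}\not\equiv0$ when $\psi(0)\neq 0$ \cite{Fock,FHHS05}. We do not prove that all the $\psi_{k,[k/2]}$ are non-zero in that case.
\end{remark}

\begin{remark}
Reading off asymptotics from the poles of a Mellin transform is the method of Kondrat'ev \cite{Kondratev}. What we add is a bound on the transform as $\re s\to\infty$, which gives convergence with the optimal radius, and a class of equations in which the expansion can be iterated. Analyticity along the collision planes goes back to \cite{FHHS04}. Our proof of it uses a deformation in the manner of Hunziker \cite{Hunziker}; see also \cite{Jecko}. For definability of harmonic functions at planar corners, see \cite{Kaiser}. The Kustaanheimo--Stiefel transform, on which \cite{FHHS09} is based, is not needed.
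\end{remark}

\section{Proofs of the main theorems}\label{sec:proofs}

The idea is to treat $\lambda$ and $\lambda^2\log\lambda$ in the expansion of $\psi(\lambda x)$ as independent complex parameters. The resulting function again solves an equation like \eqref{eq:main}, and near a point $x\perp Y_0$ of the unit sphere fewer collision planes are present. We therefore work with equations depending on parameters. The three propositions below are proved in Sections~\ref{sec:mellin} and~\ref{sec:analytic}.

Let $\cB$ be a finite set of \emph{linear} subspaces of codimension three, and let $G\subset\R^d$ be open. Let $D\subset\C^n$, $n\ge0$, be an open polydisc centred at $0$. Let $\kappa(\zeta)=\zeta^\alpha$ be a monomial, possibly equal to $1$. A \emph{family of type $(\cB,\kappa)$ on $G$} is a holomorphic map $u:D\to W^{1,2}(G)$ such that
\begin{equation}\label{eq:family}
 \Delta_xu=qu,\qquad q(\zeta,x)=\kappa(\zeta)\Big(W_0(\zeta,x)+\sum_{a\in\cB}\frac{W_a(\zeta,x)}{\delta_a(x)}\Big),
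\end{equation}
with $W_0,W_a$ holomorphic in a neighbourhood of $D\times G$ in $\C^{n+d}$. By Lemma~\ref{lem:lip} below, $u(\zeta,x)$ is locally Lipschitz in $x$, and holomorphic in $\zeta$ for each $x$. We write
\[
 \B_R=\{x\in\R^d\mid|x|<R\},\qquad K_R=\{\lambda\omega\mid\lambda\in\C,\ |\lambda|<R,\ \omega\in\Sp\}.
\]

\begin{prop}\label{prop:trans}
Let $u$ be a family of type $(\cB,\kappa)$ on a ball about $0$, and let $Y=\bigcap_{a\in\cB}a$. On a smaller ball there is a family $\tilde u$ of the same type, with parameters $(\zeta,y)$ near $0$ in $\C^n\times(Y\otimes\C)$, such that $\tilde u(\zeta,y,x)=u(\zeta,x+y)$ for real $y$.
\end{prop}

\begin{prop}\label{prop:dil}
Let $u$ be a family of type $(\cB,\kappa)$ on $\B_R$, with $W_0,W_a$ holomorphic near $D\times K_R$. There is a holomorphic map $F:D\times\{|\lambda|<R\}\times\C\to C^{0,1}(\Sp)$ such that
\[
 u(\zeta,r\omega)=F(\zeta,r,\kappa^2r^2\log r,\omega),\qquad0<r<R .
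\]
Moreover, for every $b>1$ there is a family $U(\zeta,\lambda,\mu,x)$ of type $(\cB,\kappa\lambda)$ on the shell $\{1/b<|x|<b\}$, with parameters in $D\times\{|\lambda|<R/b\}\times\C$, such that
\begin{equation}\label{eq:U}
 U(\zeta,\lambda,\kappa^2\lambda^2\log\lambda,x)=u(\zeta,\lambda x),\qquad0<\lambda<R/b .
\end{equation}
\end{prop}

\begin{prop}\label{prop:pair}
If $u$ is a family of type $(\{a\},\kappa)$ on a ball about $0$, then $u=u^{(1)}+\delta_au^{(2)}$, with $u^{(1)},u^{(2)}$ holomorphic near $0\in\C^{n+d}$.
\end{prop}

\subsection{Proof of Theorem \ref{thm:fock}}
Let $P=0$, and absorb into $W_0$ the terms of $V$ with $a\notin\cA_0$. Then $\psi$ is a family of type $(\cA_0,1)$ with $n=0$, and Proposition~\ref{prop:dil} applies for small $R$. The Taylor series of $F$ is \eqref{eq:fock}, where $\psi_{k,p}$ is the coefficient of $\lambda^{k-2p}\mu^p$. Its absolute convergence at $(\lambda,\mu)=(r,r^2T)$ is the stated bound.

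In the purely Coulombic case let $R$ be any number smaller than \eqref{eq:radius}. We must check that $1/\delta_a$ is holomorphic near $K_R$ when $0\notin a$. Let $\omega^a$ be the component of $\omega$ normal to $a$. The polynomial $\delta_a^2$ satisfies
\[
 \delta_a^2(\lambda\omega)=\delta_a(0)^2(1-\tau e^{i\theta})(1-\tau e^{-i\theta}),\qquad\tau=\lambda|\omega^a|/\delta_a(0),
\]
with $\theta$ real. For $|\lambda|<R$ both factors have positive real part. Their product therefore avoids $(-\infty,0]$, and the principal square root gives the extension. The $\psi_{k,p}$ do not depend on $R$, since they are determined by the asymptotics as $r\to0$.

For an atom all the planes contain $0$, so $R$ is arbitrary. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Fix a chain and put $\kappa_0=1$, $\kappa_j=\lambda_1\cdots\lambda_j$. For $0\le j\le m$ we construct a family $u_j$ of type $(\cA_j,\kappa_j)$ on a ball about $0$. Its parameters are
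\[
 \zeta_j=(y_0,\dots,y_j,\lambda_1,\dots,\lambda_j,\mu_1,\dots,\mu_j),\qquad y_i\in Y_i\otimes\C .
\]
For small real $x$ and $y_i$, small $\lambda_i>0$, and $\mu_i=\kappa_i^2\log\lambda_i$, it will satisfy
\begin{equation}\label{eq:ind}
 u_j(\zeta_j,x)=\psi\Big(y_0+\sum_{i=1}^j\kappa_i(e_i+y_i)+\kappa_jx\Big).
\end{equation}

Proposition~\ref{prop:trans} applied to $\psi$ gives $u_0$. Suppose $u_j$ has been constructed, with $j<m$. After shrinking the ball and the polydisc, we may apply Proposition~\ref{prop:dil} with $b=2$. Call the new parameters $\lambda_{j+1},\mu_{j+1}$, and consider
\[
 x\mapsto U(\zeta_j,\lambda_{j+1},\mu_{j+1},e_{j+1}+x)
\]
near $x=0$. If $a\in\cA_{j+1}$, then $\delta_a(e_{j+1}+x)=\delta_a(x)$. If $a\in\cA_j\setminus\cA_{j+1}$, then $1/\delta_a(e_{j+1}+x)$ is analytic near $0$, and the corresponding term can be absorbed into $W_0$. So we have a family of type $(\cA_{j+1},\kappa_{j+1})$. Proposition~\ref{prop:trans} now gives $u_{j+1}$, and \eqref{eq:ind} for $j+1$ follows from \eqref{eq:U}.

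The function $u_m(\zeta_m,0)$ is holomorphic near $\zeta_m=0$. In \eqref{eq:ind} take $x=0$, $y_0=z_0$, $y_i=\omega_i-e_i$ and $\lambda_i=r_i/r_{i-1}$. Then $\kappa_i=r_i$ and
\[
 \mu_i=r_i^2\log r_i-\lambda_i^2\,r_{i-1}^2\log r_{i-1}.
\]
This proves (a). For (c), apply Proposition~\ref{prop:pair} to $u_{m-1}$ and put $x=\lambda_m\omega_m$ in \eqref{eq:ind}. Here $X_m=a^\perp$, so $\delta_a(x)=\lambda_m$.

We prove (b) by induction on the number of planes in $\cA_0$, ignoring the other planes and assuming $\varepsilon(\ee)\le1$. If $\cA_0=\emptyset$, the only sector is a ball.

Otherwise fix a unit vector $e_1\perp Y_0$. The chains starting with $e_1$ are the $\ee=(e_1,\ee')$, where $\ee'$ is a chain for $\cA_1$. By induction, finitely many sectors $S_{\ee'}(\varepsilon(\ee)/2)$ cover $\mathcal N(e_1)\setminus\bigcup\cA_1$, for some neighbourhood $\mathcal N(e_1)$ of $0$.

Let $\omega\perp Y_0$ be a unit vector with $\omega\notin\bigcup\cA_0$ and $\omega-e_1\in\mathcal N(e_1)$. Then $\omega-e_1$ lies in one of these sectors. With $\varepsilon=\varepsilon(\ee)$ we thus have
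\[
 \omega=e_1+y+\sum_{j\ge2}r_j'\omega_j,\qquad y\in X_1,\quad|y|<\varepsilon/2,\quad r_2'<\varepsilon/2 .
\]
Note that $1/2<|e_1+y|\le1$. For $|z_0|<\varepsilon$ and $0<r<\varepsilon$, the point $z_0+r\omega$ therefore has
\[
 r_1=r|e_1+y|<\varepsilon,\qquad|\omega_1-e_1|\le2|y|<\varepsilon,\qquad\lambda_2\le2r_2'<\varepsilon .
\]
Its other coordinates $\omega_j,\lambda_j$ are those of $\omega-e_1$, so it lies in $S_\ee(\varepsilon)$. By compactness of the unit sphere of $Y_0^\perp$, finitely many $e_1$ suffice. \qed

\subsection{Proof of Corollary \ref{cor:nodal}}
Sectors and their coordinates are semialgebraic. For small $\varepsilon$, the arguments in \eqref{eq:structure} stay in a compact box near which $F$ is analytic. So $\psi$ is definable on each sector, and by (b) and compactness it is definable on $\overline\B\setminus\Sigma$. By continuity, its graph over $\overline\B$ is the closure of its graph over $\overline\B\setminus\Sigma$. Finally, every set definable in $\R_{\rm an,exp}$ is a finite union of analytic cells \cite{DM}. \qed

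\section{The Mellin transform}\label{sec:mellin}

We first record the regularity of families, using the Jastrow factor as in \cite{HHS}.

\begin{lemma}\label{lem:lip}
A family on $G$ is holomorphic with values in $C^{0,1}(K)$, for every compact $K\subset G$.
\end{lemma}

\begin{proof}
Let $\Theta=\frac12\kappa\sum_aW_a\delta_a$. Since $\Delta\delta_a=2/\delta_a$, both $\nabla\Theta$ and $\Delta\Theta-q$ are locally bounded. The function $\phi=e^{-\Theta}u$ satisfies
\[
 \Delta\phi=-2\nabla\Theta\cdot\nabla\phi+(q-\Delta\Theta-\nabla\Theta\cdot\nabla\Theta)\phi .
\]
Finitely many applications of the interior $L^p$ estimate for $\Delta$ and of Sobolev's inequality bound $\phi$ locally in $C^1$. Hence $\|u(\zeta)\|_{C^{0,1}(K)}$ is locally bounded in $\zeta$. Apply Cauchy's estimates to $u$ and to its difference quotients in $x$. They show that the Taylor series of $u$ in $\zeta$ converges in $C^{0,1}(K)$.
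\end{proof}

In the rest of this section $\|\cdot\|$ and $\|\cdot\|_1$ are the norms of $L^2(\Sp)$ and $W^{1,2}(\Sp)$. Let $\cH_l$ be the space of spherical harmonics of degree $l$, and $\Pi_l$ the orthogonal projection onto it. Put $v=1+\sum_{a\in\cB}1/\delta_a$. Hardy's inequality in $\R^3$ gives $\|vf\|\le C\|f\|_1$. For spherical harmonics one can gain a factor $\sqrt l$ over this bound, and this gain yields the optimal radius of convergence.

\begin{lemma}\label{lem:harm}
If $h\in\cH_l$ and $a\in\cB$, then $\|h/\delta_a\|^2\le(2l+d-2)\|h\|^2$.
\end{lemma}

\begin{proof}
Write $x=(\xi,y)\in\R^3\times\R^{d-3}$ with $\delta_a=|\xi|$, and regard $h$ as a harmonic polynomial. Decompose $h$ according to the angular momentum $n$ in $\xi$. The components belong to $\cH_l$, and they are orthogonal both with and without the weight $|\xi|^{-2}$.

We may therefore assume that $h$ is a sum of terms $|\xi|^{2j}Y(\xi)y^\alpha$, with $Y$ harmonic and homogeneous of degree $n$. Then $\xi\cdot\nabla_\xi h=nh+|\xi|^2g$, where $g$ is a homogeneous polynomial of degree $l-2$. In particular $g$ is orthogonal to $h$ on every sphere about $0$. The divergence theorem for the field $|h|^2|\xi|^{-2}(\xi,0)$ gives
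\[
 \|h\|^2=(2n+1)\int_{\B_1}\frac{|h|^2}{|\xi|^2}\,dx=\frac{2n+1}{2l+d-2}\,\|h/\delta_a\|^2 .\qedhere
\]
\end{proof}

Define
\[
 \cR(s)=\sum_{l\ge0}\frac{\Pi_l}{(s-l)(s+l+d-2)},\qquad\Gamma=\{s\in\C\mid\dist(s,\Z)\ge\tfrac12\}.
\]
For $\re s>-1$, $\cR(s):L^2(\Sp)\to W^{1,2}(\Sp)$ is meromorphic, with simple poles at $0,1,2,\dots$

\begin{lemma}\label{lem:res}
For $s\in\Gamma$ with $\re s\ge-\frac12$,
\[
 \|\cR(s)f\|_1\le C\|f\|,\quad\|\cR(s)f\|\le\frac{C\|f\|}{(1+|\im s|)^2},\quad\|v\cR(s)f\|\le\frac{C\|f\|}{(1+|s|)^{1/2}} .
\]
\end{lemma}

\begin{proof}
For these $s$ we have $|s+l+d-2|\ge c(1+|s|+l)$ and $|s-l|\ge c(1+|\im s|)$. This gives the first two bounds. Moreover $\sum_l|s-l|^{-2}\le C$ on $\Gamma$. By Lemma~\ref{lem:harm} and the Cauchy--Schwarz inequality,
\[
 \|v\cR(s)f\|^2\le C\|f\|^2\sum_l\frac{1+l}{|s-l|^2(1+|s|+l)^2}\le\frac{C\|f\|^2}{1+|s|}.\qedhere
\]
\end{proof}

Now let $u$ be as in Proposition~\ref{prop:dil}. Let $W^{(i)}$ denote the homogeneous part of degree $i$ in the Taylor series of $W$ in $x$, with $W^{(-1)}=0$. Then
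\begin{equation}\label{eq:qj}
 r^2q(\zeta,r\omega)=\sum_{j\ge1}r^jq_j(\zeta,\omega),\qquad q_j=\kappa\Big(W_0^{(j-2)}+\sum_{a\in\cB}\frac{W_a^{(j-1)}}{\delta_a}\Big).
\end{equation}
Cauchy's estimate in $K_R$ gives $|q_j|\le C\rho^{-j}v$ for every $\rho<R$. All constants in this section are locally uniform in $\zeta\in D$.

\begin{lemma}\label{lem:mellin}
There are holomorphic maps $u_{k,p}:D\to W^{1,2}(\Sp)$, $0\le p\le k$, such that
\begin{equation}\label{eq:coef}
 \|u_{k,p}\|_1\le C_\rho\,\rho^{-k}/p!\qquad\text{for every }\rho<R .
\end{equation}
With $u_k(t)=\sum_pt^pu_{k,p}$, we have $u(\zeta,r\,\cdot)=\sum_kr^ku_k(\log r)$ for $0<r<R$, and
\begin{equation}\label{eq:rec}
 (\partial_t+k-l)(\partial_t+k+l+d-2)\,\Pi_lu_k=\Pi_lf_k,\qquad f_k:=\sum_{j=1}^kq_ju_{k-j}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\rho<\rho_1<\rho_2<R$. Let $w=\chi u$, where $\chi\in C_0^\infty(\B_{\rho_1})$ equals $1$ on $\B_\rho$. By Lemma~\ref{lem:lip}, $w$ is Lipschitz. It satisfies $\Delta w=qw+g$, with $g$ bounded and supported in $\{\rho\le|x|\le\rho_1\}$. Write $\sigma=\re s$ and put
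\[
 \hat w(s)=\int_0^\infty r^{-s-1}w(r\,\cdot)\,dr,\qquad\hat g(s)=\int_0^\infty r^{1-s}g(r\,\cdot)\,dr .
\]
Then $\hat w$ is holomorphic for $\sigma<0$ with values in $W^{1,2}(\Sp)$, and $\hat g$ is entire with values in $L^2(\Sp)$. They satisfy
\begin{equation}\label{eq:start}
 \|\hat w(s)\|_1\le C\rho_1^{-\sigma}\quad(\sigma\le-\tfrac12),\qquad\|\hat g(s)\|\le C\rho^{-\sigma}\quad(\sigma\ge-\tfrac12).
\end{equation}

Use $r^2\Delta=(r\partial_r)^2+(d-2)r\partial_r+\Delta_\Sp$ and project the equation for $w$ onto each $\cH_l$. For $-1<\sigma<0$ this gives
\begin{equation}\label{eq:mel}
 \hat w(s)=\cR(s)f(s),\qquad f(s):=\hat g(s)+\sum_{j\ge1}q_j\hat w(s-j).
\end{equation}
The sum converges because $|q_j|\le C\rho_2^{-j}v$ and $\rho_1<\rho_2$. The right side of \eqref{eq:mel} involves $\hat w$ only at points at least one unit to the left of $s$. So \eqref{eq:mel} continues $\hat w$ meromorphically to $\C$, one strip at a time. The only poles are at $k=0,1,\dots$, and the pole at $k$ has order at most $k+1$. Away from the poles, $\hat w$ is jointly holomorphic in $(\zeta,s)$.

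For $n\ge0$ let
\[
 \Gamma_n=\{s\in\Gamma\mid|\sigma-n|\le\tfrac12\},\qquad m_n=\rho^n\sup_{s\in\Gamma_n}\|v\hat w(s)\| .
\]
If $s\in\Gamma_n$, then $s-j\in\Gamma_{n-j}$ for $j\le n$, while \eqref{eq:start} applies to $\hat w(s-j)$ for $j>n$. Hence
\begin{align*}
 \rho^n\|f(s)\|&\le C+C\sum_{j=1}^n\Big(\frac\rho{\rho_2}\Big)^jm_{n-j}+C\Big(\frac\rho{\rho_1}\Big)^n\sum_{j>n}\Big(\frac{\rho_1}{\rho_2}\Big)^j\\
 &\le C\big(1+\max_{0\le i<n}m_i\big),
\end{align*}
with $C$ independent of $n$ (the maximum is $0$ if $n=0$). The third bound of Lemma~\ref{lem:res} gives
\[
 m_n\le C(1+n)^{-1/2}\big(1+\max_{0\le i<n}m_i\big).
\]
So each $m_n$ is finite. As the prefactor tends to zero, $\sup_nm_n<\infty$. Thus $\|f\|\le C\rho^{-n}$ on $\Gamma_n$, and the first two bounds of Lemma~\ref{lem:res} give
\begin{equation}\label{eq:what}
 \|\hat w(s)\|_1\le C\rho^{-n},\qquad\|\hat w(s)\|\le\frac{C\rho^{-n}}{(1+|\im s|)^2},\qquad s\in\Gamma_n .
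\end{equation}

Define $u_k(t)=-\operatorname{Res}_{s=k}e^{(s-k)t}\hat w(s)$, that is,
\[
 u_{k,p}=-\frac1{2\pi i\,p!}\oint_{|s-k|=1/2}(s-k)^p\hat w(s)\,ds .
\]
The circle lies in $\Gamma_k$, so \eqref{eq:coef} holds for this $\rho$. By \eqref{eq:what} we may invert the Mellin transform on the line $\sigma=-\frac12$ and then move the line to $\sigma=n+\frac12$. This yields
\[
 \Big\|w(r\,\cdot)-\sum_{k=0}^nr^ku_k(\log r)\Big\|\le Cr^{n+1/2}\rho^{-n}.
\]
Letting $r\to0$ shows that the $u_k$ do not depend on $\rho$ or $\chi$. Letting $n\to\infty$ gives the expansion for $r<\rho$, and $\rho<R$ was arbitrary.

Finally, \eqref{eq:mel} gives $(s-l)(s+l+d-2)\Pi_l\hat w=\Pi_lf$. Multiplying by $e^{(s-k)t}$ and taking the residue at $s=k$, we obtain \eqref{eq:rec}.
\end{proof}

\begin{lemma}\label{lem:logs}
We have $u_{k,p}=0$ for $p>k/2$, and $u_{2n,n}\in\cH_{2n}$. Moreover, $\kappa^{-2p}u_{k,p}$ is holomorphic on $D$.
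\end{lemma}

\begin{proof}
Let $h\in\cH_{k-j}$. Then $W_0^{(j-2)}h$ is a polynomial of degree $k-2$, and $W_a^{(j-1)}h/\delta_a$ has parity $(-1)^{k-1}$ under $\omega\mapsto-\omega$. Both are orthogonal to $\cH_k$, so
\begin{equation}\label{eq:nonres}
 \Pi_k\,(q_j/\kappa)\,\Pi_{k-j}=0 .
\end{equation}

Write $f_k=\sum_pt^pf_{k,p}$, and solve \eqref{eq:rec} in polynomials in $t$. Since $2k+d-2>0$, we find the following, with coefficients independent of $\zeta$:
\begin{itemize}
\item[(i)] for $l\ne k$, $\Pi_lu_{k,p}$ is a linear combination of the $\Pi_lf_{k,p'}$ with $p'\ge p$;
\item[(ii)] for $p\ge1$, $\Pi_ku_{k,p}$ is a linear combination of the $\Pi_kf_{k,p'}$ with $p'\ge p-1$.
\end{itemize}

We prove the first two assertions by induction on $k$, starting from $f_0=0$. If $k=2n$, then $\deg f_k\le n-1$. Hence $\deg u_k\le n$ and $u_{k,n}\in\cH_k$. If $k=2n+1$, then $\deg f_k\le n$ and $f_{k,n}=q_1u_{2n,n}$. Hence $\Pi_kf_{k,n}=0$ by \eqref{eq:nonres}, and $\deg u_k\le n$.

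For the last assertion we show, again by induction on $k$, that $\kappa^{2p}$ divides $u_{k,p}$ and that $\kappa^{2p+1}$ divides $(1-\Pi_k)u_{k,p}$. Divisibility by a monomial means that certain Taylor coefficients vanish, so it may be checked after applying each $\Pi_l$. By the induction hypothesis and \eqref{eq:qj}, $\kappa^{2p+1}$ divides $f_{k,p}$. By \eqref{eq:nonres},
\[
 \Pi_kf_{k,p}=\sum_j\Pi_k\,q_j(1-\Pi_{k-j})u_{k-j,p},
\]
which is divisible by $\kappa^{2p+2}$. Now (i) and (ii) complete the induction.
\end{proof}

\section{Analyticity of translations and dilations}\label{sec:analytic}

\begin{proof}[Proof of Proposition~\ref{prop:trans}]
Shrink $D$ so that $W_0,W_a$ are bounded on $D$ times a complex ball about $0$. Let $\varepsilon$ be small, and let $\chi\in C_0^\infty(\B_\varepsilon;[0,1])$ equal $1$ on $\B_{\varepsilon/2}$. For small $y\in Y\otimes\C$ put
\[
 \Phi_y(x)=x+\chi(x)y,\qquad J_y=\det\Phi_y',\qquad A_y=J_y(\Phi_y')^{-1}(\Phi_y')^{-T}.
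\]
Let $q_y$ be given by \eqref{eq:family}, with $W_0,W_a$ evaluated at $(\zeta,\Phi_y(x))$ and $\delta_a$ evaluated at $x$. By Hardy's inequality,
\[
 \mathfrak b_{\zeta,y}(f,\varphi)=\int_{\B_\varepsilon}\big(A_y\nabla f\cdot\nabla\varphi+J_yq_yf\varphi\big)\,dx
\]
is a bounded bilinear form on $W^{1,2}\times W_0^{1,2}$. It depends holomorphically on $(\zeta,y)$.

For $f,\varphi\in W_0^{1,2}(\B_\varepsilon)$, the inequalities of Hardy and Poincar\'e bound the second term by $C\varepsilon\|\nabla f\|_2\|\nabla\varphi\|_2$, as long as $|J_y|\le2$. Choose first $\varepsilon$ and then the range of $y$ so small that, on $W_0^{1,2}\times W_0^{1,2}$, the form differs from the Dirichlet form by at most $\frac12$ in norm. By a Neumann series there is a unique
\[
 \tilde u(\zeta,y)\in u(\zeta)+W_0^{1,2}(\B_\varepsilon)\quad\text{with}\quad\mathfrak b_{\zeta,y}(\tilde u,\cdot)=0,
\]
and it is holomorphic in $(\zeta,y)$.

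For real $y$, the map $\Phi_y$ is a diffeomorphism of $\B_\varepsilon$ equal to the identity near the boundary. Also $\delta_a\circ\Phi_y=\delta_a$, because $y\in a$. Thus $u(\zeta)\circ\Phi_y$ solves the same problem, and so it equals $\tilde u(\zeta,y)$. On $\B_{\varepsilon/2}$ we have $A_y=I$ and $J_y=1$, so there $\tilde u$ is the required family.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dil}]
Let $\tilde u_{k,p}=\kappa^{-2p}u_{k,p}$, which is holomorphic by Lemma~\ref{lem:logs}. Let $D'\Subset D$ be a concentric polydisc. On its distinguished boundary $|\kappa|$ is a positive constant. By \eqref{eq:coef} and the maximum principle, there is $L$ such that
\[
 \|\tilde u_{k,p}\|_{W^{1,2}(\Sp)}\le C_\rho L^p\rho^{-k}/p!\qquad\text{on }D',\text{ for all }\rho<R .
\]
Therefore
\[
 U(\zeta,\lambda,\mu,x):=\sum_k\sum_{p\le k/2}\lambda^{k-2p}\big(\mu+\kappa^2\lambda^2\log|x|\big)^p\,|x|^k\,\tilde u_{k,p}\Big(\zeta,\frac x{|x|}\Big)
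\]
converges in $W^{1,2}(\{1/b<|x|<b\})$, locally uniformly for $\zeta\in D$, $|\lambda|<R/b$ and $\mu\in\C$. By Lemma~\ref{lem:mellin} it satisfies \eqref{eq:U}.

Put
\[
 q^\lambda(\zeta,x)=\kappa\lambda\Big(\lambda W_0(\zeta,\lambda x)+\sum_{a\in\cB}\frac{W_a(\zeta,\lambda x)}{\delta_a(x)}\Big).
\]
This has the form \eqref{eq:family} with the monomial $\kappa\lambda$. For $\lambda>0$ it equals $\lambda^2q(\zeta,\lambda x)$.

We claim that $\Delta U=q^\lambda U$ for all values of the parameters. Given a test function $\varphi$ on the shell, the function
\[
 I(\zeta,\lambda,\mu)=\int(\nabla U\cdot\nabla\varphi+q^\lambda U\varphi)\,dx
\]
is holomorphic. By \eqref{eq:U} it vanishes when $\lambda>0$ and $\mu=\kappa^2\lambda^2\log\lambda$. Fix $\zeta$ with $\kappa\ne0$ and write $I=\sum c_{jp}\lambda^j\mu^p$. Then, for every $n$,
\[
 \sum_{j+2p\le n}c_{jp}\,\kappa^{2p}\lambda^{j+2p}(\log\lambda)^p=O(\lambda^{n+1/2})\qquad(\lambda\downarrow0).
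\]
This forces all the $c_{jp}$ to vanish. By continuity in $\zeta$ we get $I\equiv0$, so $U$ is a family of type $(\cB,\kappa\lambda)$.

Let $F$ be the restriction of $U$ to $|x|=1$. It does not depend on $b$. By Lemma~\ref{lem:lip} it is holomorphic with values in $C^{0,1}(\Sp)$ for $|\lambda|<R/b$. Now let $b\downarrow1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pair}]
Let $\cP_k$ be the space of homogeneous polynomials of degree $k$, with $\cP_k=0$ for $k<0$. We first note that
\begin{equation}\label{eq:bij}
 \Delta:\delta_a\cP_{k-1}\to\delta_a^{-1}\cP_{k-1}\quad\text{is bijective.}
\end{equation}
Indeed, the two spaces have the same dimension. If $\delta_aB$ is harmonic, then it belongs to $\cP_k$. It also has parity $(-1)^{k-1}$, so it vanishes.

Shrink the ball and $D$ so that Proposition~\ref{prop:dil} applies. We claim that $u_k$ does not depend on $t$, and that
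\[
 |x|^ku_k(x/|x|)=A_k+\delta_aB_k,\qquad A_k\in\cP_k,\quad B_k\in\cP_{k-1}.
\]
Suppose this holds for all smaller indices. By \eqref{eq:qj},
\[
 |x|^{k-2}f_k(x/|x|)\in\cP_{k-2}+\delta_a^{-1}\cP_{k-1}.
\]
By \eqref{eq:bij} and $\Delta\cP_k=\cP_{k-2}$, this function is the Laplacian of an element of $\cP_k+\delta_a\cP_{k-1}$. The restriction of that element to $\Sp$ is a $t$-independent solution of \eqref{eq:rec}. Any two solutions of \eqref{eq:rec} which are polynomial in $t$ differ by an element of $\cH_k$. The claim follows.

The terms $A_k$ and $\delta_aB_k$ are the parts of $u_k$ of opposite parity. They are therefore holomorphic in $\zeta$. By Proposition~\ref{prop:dil} they are bounded by $C\rho^{-k}$ on $\B_1$, locally uniformly in $\zeta$. Hence $|A_k|+|B_k|\le C\rho^{-k}$ on a fixed closed cube in $\B_1\setminus a$.

By Bernstein's inequality in each variable, a polynomial of degree at most $k$ which is bounded by $1$ on this cube is bounded by $L^k$ on the complex unit polydisc, with $L$ independent of $k$. By homogeneity, $u^{(1)}=\sum_kA_k$ and $u^{(2)}=\sum_kB_k$ therefore converge uniformly near $0\in\C^{n+d}$.
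\end{proof}

\section{Optimality}\label{sec:sharp}

In this section we prove Proposition~\ref{prop:sharp}. From now on $\xi,\eta\in\R^3$, and we write $r=|\xi|$, $s=|\eta|$.

\subsection{Simultaneous pair collisions}
Use orthonormal coordinates centred at $P$: $\xi=x_1$, $\eta=(x_2-x_3)/\sqrt2$, and remaining variables $z$. The equation becomes
\begin{equation}\label{eq:two}
 h_\xi\psi+h_\eta\psi+\Delta_z\psi=W\psi,\qquad h_\xi=\Delta_\xi-\frac\alpha r,\quad h_\eta=\Delta_\eta-\frac\beta s,
\end{equation}
with $\alpha\beta\ne0$ and $W$ analytic. Let $\cO$ be the ring of analytic germs at $P$, and let
\[
 M=\cO+r\cO+s\cO+rs\cO .
\]
This sum is direct. To see this, replace $(\xi,\eta)$ by $(\sigma\xi,\tau\eta)$ in a linear relation and continue analytically to $\sigma,\tau=\pm1$. Since $r^2$ and $s^2$ are coprime in $\cO$, we have $r^{-1}M\cap s^{-1}M=M$.

Put $T_\xi=rh_\xi$ and $D_\xi=\xi\cdot\nabla_\xi$, and define $T_\eta,D_\eta$ likewise. The operators $T_\xi,T_\eta$ map $M$ to $M$ and commute. Write $f\in M$ as $f_0+rf_1$, with $f_0,f_1\in\cO+s\cO$. Then, modulo $rM$ and for any $g\in\cO$,
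\begin{equation}\label{eq:cusp}
 T_\xi f\equiv2(1+D_\xi)f_1-\alpha f_0,\qquad T_\xi(gf)\equiv g\,T_\xi f+2(D_\xi g)f_1 .
\end{equation}
The analogous formulas hold for $T_\eta$ modulo $sM$.

Suppose that $\psi=\psi_{00}+r\psi_{10}+s\psi_{01}+rs\psi_{11}\in M$. By \eqref{eq:two}, both $h_\xi\psi$ and $h_\eta\psi$ lie in $r^{-1}M\cap s^{-1}M=M$. Then so does $\phi=h_\xi h_\eta\psi=h_\eta h_\xi\psi$. Applying $T_\xi T_\eta$ to \eqref{eq:two} gives
\[
 T_\xi T_\eta(W\psi)=sT_\xi\phi+rT_\eta\phi+rs\Delta_z\phi\in rM+sM .
\]

On the other hand, $T_\xi\psi\in rM$ and $T_\eta\psi\in sM$. The second inclusion implies $T_\eta(\psi_{10}+s\psi_{11})\in sM$. The first formula in \eqref{eq:cusp} now gives $4\psi_{11}(P)=\alpha\beta\,\psi(P)\ne0$. The second formula, used twice, gives
\[
 T_\eta T_\xi(W\psi)\equiv4(D_\xi D_\eta W)\,\psi_{11}\pmod{rM+sM}.
\]
We conclude that $D_\xi D_\eta W\in r^2\cO+s^2\cO$.

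Let $y\ne0$ be the common position of electrons $2$ and $3$ at $P$. Choose $e\in\C^3$ with $e\cdot e=0$ and $e\cdot y\ne0$. By what we have shown, $D_\xi D_\eta W$ vanishes on the complex line $\xi=\eta=\tau e$, $z=0$. But at $z=0$, the only terms of $W$ involving both $\xi$ and $\eta$ are $\sum_\pm|y\pm\eta/\sqrt2-\xi|^{-1}$. So on this line
\[
 D_\xi D_\eta W=-\tau^3(e\cdot\nabla_y)^3|y|^{-1}+O(\tau^4)=15\,\tau^3\frac{(e\cdot y)^3}{|y|^7}+O(\tau^4).
\]
This contradiction proves (a). \qed

\subsection{The highest powers of the logarithm}
Let $Q=\nabla_\xi\cdot\nabla_\eta$ and $\Delta_c=\Delta_\xi+\Delta_\eta+2cQ$, for $|c|<1$. Choose linear coordinates $x\in\R^6$ in which $\Delta_c$ is the Laplacian. The expansion \eqref{eq:fock} refers to these coordinates. Let $V_0$ be the Coulomb potential in $H$, and put
\[
 h_n=|x|^{2n}\psi_{2n,n},\qquad g_n=|x|^{2n+1}\psi_{2n+1,n}.
\]
For $f$ homogeneous of degree $2n$, let $\pi_cf$ be the harmonic polynomial of degree $2n+2$ which equals $\Pi_{2n+2}f$ on $\Sp$. The map $\pi_c$ annihilates polynomials of degree $2n$. It also annihilates $\Delta_cw$ for $w\in rs\cP_{2n}$.

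By Lemma~\ref{lem:logs}, $h_n$ is a harmonic polynomial. The top coefficients in \eqref{eq:rec}, together with \eqref{eq:nonres}, give
\begin{equation}\label{eq:top}
 h_0=\psi(0),\qquad\Delta_cg_n=V_0h_n,\qquad(n+1)(4n+8)\,h_{n+1}=\pi_c(V_0g_n).
\end{equation}
By \eqref{eq:nonres}, adding a harmonic polynomial of degree $2n+1$ to $g_n$ does not change $h_{n+1}$. So $h_n/\psi(0)$ is a polynomial in $Z$ which does not depend on $E$ or $\psi$. Its $Z^{2n}$ coefficient is obtained from \eqref{eq:top} with $h_0=1$ and $V_0=1/r+1/s$. From now on we take these data.

Then $h_n$, as a polynomial in $(\xi,\eta)$, is analytic in $c\in(-1,1)$. Indeed, $g_n$ is found from \eqref{eq:bij} by finite-dimensional linear algebra, and $\pi_c$ is given by Gaussian integrals whose covariance is analytic in $c$. It suffices to show that $h_n$ does not vanish identically in $c$. For then, outside the stated exceptional sets, all the original $h_n$ are non-zero, and by \eqref{eq:top} so are all the $g_n$.

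For polynomials $p$ in $\xi$, use \eqref{eq:bij} and induction on the degree to define $K_\xi p$, equal to $r$ times a polynomial, by
\[
 \Delta_\xi K_\xi p=K_\xi\Delta_\xi p+p/r .
\]
The operator $K_\xi$ commutes with rotations. If $Y$ is harmonic and homogeneous of degree $n$, then $K_\xi Y=rY/(2n+2)$. Let $C_\xi=[\nabla_\xi,K_\xi]$, and define $K_\eta,C_\eta$ likewise.

Let $h\in\cP_{2n}$ satisfy $\Delta_ch=0$. Let $G_1\in r\cP_{2n}$ and $G_2\in s\cP_{2n}$ solve $\Delta_cG_1=h/r$ and $\Delta_cG_2=h/s$. On functions polynomial in $\xi$ we have
\[
 \Delta_cK_\xi=K_\xi\Delta_c+r^{-1}+2c[Q,K_\xi],
\]
and similarly for $\eta$. Hence $G_1=K_\xi h+O(c)$ and $G_2=K_\eta h+O(c)$. For $w=K_\eta G_1+K_\xi G_2-K_\xi K_\eta h$ the same identities give
\[
 \Delta_cw=\frac{G_1}s+\frac{G_2}r+2c\,C_\xi\cdot C_\eta h+O(c^2).
\]
The errors are linear in $h$ and lie in fixed finite-dimensional spaces. Since $G_1/r$ and $G_2/s$ are polynomials, it follows that
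\[
 \pi_c\big(V_0(G_1+G_2)\big)=-2c\,\pi_0(C_\xi\cdot C_\eta h)+O(c^2).
\]
Consequently $h_n=c^n(h_n^0+O(c))$, where $h_0^0=1$ and $h_{n+1}^0$ is a non-zero multiple of $\pi_0(C_\xi\cdot C_\eta h_n^0)$.

The polynomial $h_n^0$ is invariant under simultaneous rotations of $\xi$ and $\eta$. Let $\theta$ be the angle between these vectors, and let $P_l$ be the Legendre polynomials. Then
\[
 h_n^0=\beta_nr^ns^nP_n(\cos\theta)+\sum_{l<n}\phi_l(r,s)P_l(\cos\theta).
\]
The operator $C_\xi$ changes the angular momentum in $\xi$ by one. For $Y$ harmonic and homogeneous of degree $n$, the function $C_\xi Y$ equals $\xi Y/((2n+2)r)$ up to terms of angular momentum $n-1$. So the $P_{n+1}$ component of $C_\xi\cdot C_\eta h_n^0$ is
\[
 \beta_n\,\frac{n+1}{(2n+1)(2n+2)^2}\;r^ns^nP_{n+1}(\cos\theta).
\]
Its scalar product on $\Sp$ with the harmonic polynomial $r^{n+1}s^{n+1}P_{n+1}(\cos\theta)$ is a positive multiple of $\beta_n$. Hence $\beta_{n+1}$ is a non-zero multiple of $\beta_n$. As $\beta_0=1$, all the $h_n^0$ are non-zero. This proves (b). \qed

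\begin{thebibliography}{99}

\bibitem{ACN} B.~Ammann, C.~Carvalho and V.~Nistor, \emph{Regularity for eigenfunctions of Schr\"odinger operators}, Lett. Math. Phys. \textbf{101} (2012), 49--84.

\bibitem{AMN} B.~Ammann, J.~Mougel and V.~Nistor, \emph{A regularity result for the bound states of $N$-body Schr\"odinger operators: blow-ups and Lie manifolds}, arXiv:2012.13902.

\bibitem{DE} Yu.~N. Demkov and A.~M. Ermolaev, \emph{Fock expansion for the wave functions of a system of charged particles}, Soviet Phys. JETP \textbf{9} (1959), 633--635.

\bibitem{DM} L.~van den Dries and C.~Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. \textbf{85} (1994), 19--56.

\bibitem{Ehrlacher} V.~Ehrlacher, \emph{Cut-off Jastrow factors and spectral Barron regularity of Coulombic electronic wave functions}, arXiv:2607.02492.

\bibitem{FFS} H.-J. Flad, G.~Flad-Harutyunyan and B.-W. Schulze, \emph{Explicit Green operators for quantum mechanical Hamiltonians. II. Edge type singularities of the helium atom}, arXiv:1801.07552.

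\bibitem{Fock} V.~A. Fock, \emph{On the Schr\"odinger equation of the helium atom}, Izv. Akad. Nauk SSSR Ser. Fiz. \textbf{18} (1954), 161--174.

\bibitem{FHHS04} S.~Fournais, M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof and T.~{\O}stergaard S{\o}rensen, \emph{Analyticity of the density of electronic wavefunctions}, Ark. Mat. \textbf{42} (2004), 87--106.

\bibitem{FHHS05} S.~Fournais, M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof and T.~{\O}stergaard S{\o}rensen, \emph{Sharp regularity results for Coulombic many-electron wave functions}, Comm. Math. Phys. \textbf{255} (2005), 183--227.

\bibitem{FHHS09} S.~Fournais, M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof and T.~{\O}stergaard S{\o}rensen, \emph{Analytic structure of many-body Coulombic wave functions}, Comm. Math. Phys. \textbf{289} (2009), 291--310; arXiv:0806.1004.

\bibitem{FS} S.~Fournais and T.~{\O}stergaard S{\o}rensen, \emph{Estimates on derivatives of Coulombic wave functions and their electron densities}, J. Reine Angew. Math. \textbf{775} (2021), 1--38.

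\bibitem{Hill} R.~N. Hill, \emph{Rates of convergence and error estimation formulas for the Rayleigh--Ritz variational method}, J. Chem. Phys. \textbf{83} (1985), 1173--1196.

\bibitem{HHS} M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof and T.~{\O}stergaard S{\o}rensen, \emph{Electron wavefunctions and densities for atoms}, Ann. Henri Poincar\'e \textbf{2} (2001), 77--100.

\bibitem{Hunziker} W.~Hunziker, \emph{Distortion analyticity and molecular resonance curves}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{45} (1986), 339--358.

\bibitem{Jecko} T.~Jecko, \emph{A new proof of the analyticity of the electronic density of molecules}, Lett. Math. Phys. \textbf{93} (2010), 73--83.

\bibitem{Kaiser} T.~Kaiser, \emph{The Dirichlet problem in the plane with semianalytic raw data, quasianalyticity and o-minimal structures}, arXiv:0705.1926.

\bibitem{Kato} T.~Kato, \emph{On the eigenfunctions of many-particle systems in quantum mechanics}, Comm. Pure Appl. Math. \textbf{10} (1957), 151--177.

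\bibitem{Kondratev} V.~A. Kondrat'ev, \emph{Boundary value problems for elliptic equations in domains with conical or angular points}, Trudy Moskov. Mat. Obshch. \textbf{16} (1967), 209--292.

\bibitem{Leray} J.~Leray, \emph{Sur les solutions de l'\'equation de Schr\"odinger atomique et le cas particulier de deux \'electrons}, Lecture Notes in Phys. \textbf{195}, Springer, 1984, 235--247.

\bibitem{Macek} J.~H. Macek, \emph{Application of the Fock expansion to doubly excited states of the helium atom}, Phys. Rev. \textbf{160} (1967), 170--174.

\bibitem{MY} P.~Ming and H.~Yu, \emph{Sharp Barron regularity results for Coulombic many-electron wave functions}, arXiv:2608.22252.

\bibitem{Morgan} J.~D. Morgan III, \emph{Convergence properties of Fock's expansion for S-state eigenfunctions of the helium atom}, Theor. Chim. Acta \textbf{69} (1986), 181--223.

\end{thebibliography}

\end{document}
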